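# The contact process has a weak survival phase if and only if the graph is nonamenable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the thresholds for global and local survival of the contact process on a transitive graph differ if and only if the graph is nonamenable. This answers a question recorded by Lyons in 2000. We also prove that the local survival transition is sharp on every transitive graph. Finally, we extend the theorem of Louidor, Tessler and Vandenberg-Rodes on the Williams–Bjerknes model from regular trees to all transitive graphs.

## 1. Introduction

Throughout, $G=(V,E)$ is an infinite, connected, simple, vertex-transitive graph of finite degree $d$, with a root $o$. It is *amenable* if $\inf|\partial F|/|F|=0$, the infimum being over finite nonempty $F\subset V$.

In the contact process $\xi_t^A$, started from the infected set $A$, each infected vertex recovers at rate $1$ and infects each neighbour at rate $\lambda$. The thresholds for global and local survival are
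$$\lambda_1=\inf\{\lambda:\mathbb P(\xi^o_t\ne\emptyset\text{ for all }t)>0\},$$
$$\lambda_2=\inf\{\lambda:\mathbb P(o\in\xi^o_t\text{ for arbitrarily large }t)>0\}.$$
They satisfy $0<\lambda_1\le\lambda_2<\infty$. Lyons [Ly, §8] asks whether $\lambda_1=\lambda_2$ on all amenable transitive graphs, and whether $\lambda_1<\lambda_2$ on all nonamenable ones.

### Previous results

* Bezuidenhout and Grimmett [BG1] proved $\lambda_1=\lambda_2$ on $\mathbb Z^d$.
* On regular trees, $\lambda_1<\lambda_2$ was proved by Pemantle [P] for $d\ge4$, and by Liggett [Li] and Stacey [St] for $d=3$. Huang [Hu] treated periodic trees. Lalley [La] proved that on regular trees $\mathbb P(o\in\xi_t^o)$ decays exponentially below $\lambda_2$.
* Schonmann [Sc] proved $\lambda_1<\lambda_2$ when the edge-isoperimetric constant is at least $d/\sqrt2$.
* Aizenman and Jung [AJ] proved that the transition at $\lambda_1$ is sharp on all transitive graphs.
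* Swart [Sw] proved extinction at $\lambda_1$ on nonamenable groups. He also gave reasons to doubt that amenability is the dividing line, pointing to amenable groups of exponential growth.
* Without transitivity, nonamenability does not force two transitions [PS].

For undirected percolation, the analogous inequality $p_c<p_u$ on nonamenable graphs was recently proved in [O]. The amenable case for percolation is the Burton–Keane argument, which does not apply to oriented paths.

### New results

**Theorem 1.** *$\lambda_1<\lambda_2$ if and only if $G$ is nonamenable.*

Put $k_t(x,y)=\mathbb P(y\in\xi_t^x)$, and let $\|\cdot\|$ denote the norm on $\ell^2(V)$ and its operator norm.

**Theorem 2.** *If $\lambda<\lambda_2$, there are $c,C>0$ such that $\|k_t\|\le Ce^{-ct}$ for all $t$. If $\lambda>\lambda_2$, then $\limsup_{t\to\infty}k_t(o,o)>0$.*

In the Williams–Bjerknes (biased voter) model $\zeta_t$, infected vertices infect each neighbour at rate $\beta>1$, and healthy vertices heal each neighbour at rate $1$. Louidor, Tessler and Vandenberg-Rodes [LTV] proved that on regular trees its thresholds for local and for complete survival coincide. We remove the restriction to trees.

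**Theorem 3.** *Suppose the Williams–Bjerknes model on $G$ survives locally with positive probability at rate $\beta_0>1$, and let $\beta>\beta_0$. From any initial configuration, almost surely either the infection dies out or every vertex is eventually infected forever.*

We do not determine the behaviour at $\lambda_2$, and we do not prove complete convergence for the contact process above $\lambda_2$.

### Methods

Section 3 proves Theorem 2 and the amenable half of Theorem 1. The new ingredient is a lower bound on the number of pivotal bonds of a point-to-point connection, obtained by counting them from both ends. Decomposing at pivotal bonds and iterating the resulting inequality go back to Menshikov [M]. The use of the $\ell^2$ norm follows Hutchcroft [H].

Section 4 proves the nonamenable half. Our endpoint rules are a space-time analogue of the local endpoint maps of [O], and the outline is similar: construct dispersive rules, bound the mean cluster size, then bound the norm. The Markov property lets us replace the surgery and deformation arguments of [O] by second-moment estimates. We use no result of [O], and we do not need unimodularity.

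Section 5 proves Theorem 3 and is independent of the rest.

## 2. Preliminaries

We use the graphical representation and write $(x,s)\to(y,t)$ if an infection path joins these points. The arrows used by a path are its *jumps*. Set
$$m_t=\mathbb E|\xi_t^o|,\qquad M_t=\max_{s\le t}m_s,\qquad \kappa_t=\sup_{x,y}k_t(x,y).$$
Inequalities between kernels are entrywise, and *invariant* means invariant under $\operatorname{Aut}(G)$. For a nonnegative invariant kernel $S$, write $\|S\|_1=\sum_yS(o,y)$.

The kernel $k_t$ is invariant, and it is symmetric by time reversal. Additivity, the Markov property and the Schur test give
$$k_{s+t}\le k_sk_t,\qquad \kappa_t^2\le k_{2t}(o,o),\qquad \|k_t\|\le m_t. \tag{1}$$
In particular $m_t$ and $\|k_t\|$ are submultiplicative. Also,
$$\mathbb E\,\#\{\text{paths from }(o,0)\text{ of duration }t\text{ with }j\text{ jumps}\}\le(\lambda dt)^j/j!. \tag{2}$$
It follows that $k_t(o,\cdot)\in\ell^1(V)$ is continuous in $(\lambda,t)$, and hence so is $k_t$ in operator norm. The expected number of recoveries at $o$ is $\int_0^\infty k_t(o,o)\,dt$, so
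$$\int_0^\infty k_t(o,o)\,dt<\infty\quad\Longrightarrow\quad\text{no local survival}. \tag{3}$$

**Discretisation.** We use the standard approximation by independent oriented bond percolation on $V\times h\mathbb N$; see [BG2]. Each vertical bond from $(x,s)$ to $(x,s+h)$ is open with probability $e^{-h}$. Each jump from $(x,s)$ to $(y,s+h)$, where $y\sim x$, is open with probability $\lambda h$.

As $h\to0$, joint probabilities of finitely many connections converge, with or without a bound on the number of jumps. Moreover $k_s(o,\cdot)$ converges in $\ell^1$, uniformly for bounded $s$. Indeed, (2) holds in both models and reduces these claims to a finite graph. In the discrete model we may use the Harris and BK inequalities and Russo's formula.

We need two further facts about the discrete model.

**(P1)** Order a finite family of paths, and let $\Pi$ be the first open one. Given $\Pi=\pi$, the configuration is stochastically dominated by $\omega\cup\pi$, where $\omega$ has the unconditioned law. This follows from Harris's inequality, because $\{\Pi=\pi\}$ is the intersection of $\{\pi\text{ is open}\}$ with a decreasing event.

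**(P2)** Suppose $\pi$ makes $j$ jumps during a time interval of length $t$. Among the bonds in that interval, those not in $\pi$ but with tail on $\pi$ have probabilities summing to at most $\lambda dt+j$. The same holds with heads in place of tails.

## 3. Sharpness, and the amenable case

Fix $\lambda$. For $\eta\ge0$, a superscript $\eta$ refers to the process with infection rate $\lambda e^{-\eta}$ and recovery rate $1+\eta$. This is a linear time change of the contact process with parameter $\lambda e^{-\eta}/(1+\eta)$. Define
$$\psi_t^\eta=\frac1t\max\Big\{1,\ \sup_{s\le t}s\,\kappa_s^\eta\Big\}.$$
This quantity is nonincreasing in $\eta$.

**Proposition 4.** *There are $c,\varepsilon_0>0$, depending only on $\lambda d$, such that if $\psi_t^\eta\le\varepsilon_0$, then for all $\Delta\ge0$,*
$$k_t^{\eta+\Delta}\le\exp\!\big(-c\Delta/\sqrt{\psi_t^\eta}\big)\,k_t^\eta .$$

*Proof.* Put $\psi=\psi_t^\eta$. Work in the discrete model, with small mesh $h$ dividing $t$, at any parameter $\eta'\ge\eta$. Constants $C$ depend only on $\lambda d$.

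Fix $x,y$ and let $\mathcal C=\{(x,0)\to(y,t)\}$. Give vertical bonds weight $\mu(e)=h$ and jumps weight $\mu(e)=1$. On $\mathcal C$, call a bond *pivotal* if every open path realising $\mathcal C$ uses it. Let $\Lambda$ be the total weight of the pivotal bonds. The probability that $e$ is open is proportional to $e^{-\eta'\mu(e)}$, so Russo's formula gives
$$-\frac{d}{d\eta'}\log\mathbb P(\mathcal C)=\mathbb E[\Lambda\mid\mathcal C]. \tag{4}$$

*Step 1: double connections.* Let $\Omega$ be a set of sites, and let $u,w\in\Omega$, with $w$ later than $u$ by time $s>0$. Write $u\Rightarrow w$ if two bond-disjoint open paths join $u$ to $w$. This requires $s\ge2h$. Put $\hat\kappa_s=\max(\kappa_{s-h},\kappa_{s-2h})$. Let $\mathcal J$ be the event that $u\to w$ in $\Omega$ and some jump into $w$ is pivotal for this connection. We claim that
$$\mathbb P(u\Rightarrow w\text{ in }\Omega)\le Ch\hat\kappa_s\,\mathbb E\big[(h+\mathbf 1_{\mathcal J})\mathbf 1\{u\to w\text{ in }\Omega\}\big]. \tag{5}$$

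Consider the events that some open path from $u$ to $w$ in $\Omega$

* starts with a jump ($\mathcal E_1$),
* starts and ends with a jump ($\mathcal E_2$),
* ends with a jump ($\mathcal E_3$).

Then $\mathbb P(\mathcal E_1)\le\lambda dh\hat\kappa_s$ and $\mathbb P(\mathcal E_2)\le(\lambda dh)^2\hat\kappa_s$. On $\mathcal E_3\setminus\mathcal J$, some jump into $w$ is open and the connection holds without it. Hence
$$\mathbb P(\mathcal E_3)\le\mathbb P(\mathcal J)+\lambda dh\,\mathbb P(u\to w\text{ in }\Omega).$$
Of two bond-disjoint paths, one starts with a jump. If that path does not end with a jump, the other one does. So either $\mathcal E_2$ and $\{u\to w\text{ in }\Omega\}$ occur disjointly, or $\mathcal E_1$ and $\mathcal E_3$ do. The BK inequality gives (5).

*Step 2: conditioning from both ends.* Add two always-open bonds of weight $0$, one from a new site $a$ to $(x,0)$ and one from $(y,t)$ to a new site $b$. Count them as pivotal.

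Fix bonds $e,e'$ such that the head $u$ of $e$ precedes the tail $w$ of $e'$ by time $s>0$. In the configuration with $e,e'$ removed, let $K$ be the set of sites reachable from $a$, and let $K'$ be the set of sites from which $b$ is reachable. We consider only times in $[0,t]$.

Let $\mathcal G$ record $K$, $K'$, and the states of $e$, $e'$ and all bonds with tail in $K$ or head in $K'$. Given $\mathcal G$, the bonds inside $\Omega=(K\cup K')^c$ have their original product law.

The event $\mathcal C\cap\{e,e'\text{ pivotal}\}$ occurs exactly when both of the following hold:

1. $e,e'$ are open, the tail of $e$ is in $K$, the head of $e'$ is in $K'$, $K\cap K'=\emptyset$, and $u,w\in\Omega$;
2. $u\to w$ in $\Omega$.

Indeed, pivotality forces condition 1. Under condition 1, any open path from $u$ to $w$ avoids $K$, since $w\notin K$, and avoids $K'$, since $u\notin K'$. Conversely, under both conditions $\mathcal C$ holds, and after deleting $e$ only $K$ is reachable from $a$. So $e$ is pivotal, and by symmetry so is $e'$.

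Condition 1 is $\mathcal G$-measurable. When both conditions hold, $\mathcal G$ also determines the total weight $\Lambda_{\le e}$ of the pivotal bonds up to $e$, and the total weight $\Lambda_{\ge e'}$ of those from $e'$ onwards. The remaining pivotal bonds are those of the connection in condition 2. If there are none, Menger's theorem gives $u\Rightarrow w$ in $\Omega$.

For $n\ge1$, set
$$F_{e,e'}=\mathcal C\cap\{e,e'\text{ pivotal},\ \Lambda_{\le e}\le n,\ \Lambda_{\ge e'}\le n\}.$$
Applying (5) conditionally on $\mathcal G$ gives
$$\mathbb P(F_{e,e'},\text{ no pivotal bond between }e\text{ and }e')\le Ch\hat\kappa_s\,\mathbb E\big[(h+\mathbf 1_{\mathcal J})\mathbf 1_{F_{e,e'}}\big]. \tag{6}$$

*Step 3: summation.* In any configuration, at most $n/h+1$ choices of pivotal $e$ have $\Lambda_{\le e}\le n$. Likewise at most $n/h+1$ choices of pivotal $e'$ have $\Lambda_{\ge e'}\le n$, and at most $n+1$ of these are immediately preceded by a pivotal jump. Therefore
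$$\sum_{e,e'}h(h+\mathbf 1_{\mathcal J})\mathbf 1_{F_{e,e'}}\le2(n+1)^2 .$$
On $\mathcal C\cap\{\Lambda\le n\}$, the gaps between consecutive pivotal bonds have total duration at least $t-n$. For small $h$ we have $s\hat\kappa_s\le2t\psi$ for all $s\le t$, uniformly in $\eta'\ge\eta$. Multiplying (6) by $s$ and summing, we obtain
$$(t-n)\,\mathbb P(\mathcal C,\Lambda\le n)\le Cn^2\,t\psi\,\mathbb P(\mathcal C).$$

Take $n=c_0\psi^{-1/2}$ and $\varepsilon_0=c_0^2$, with $c_0$ small. Since $1/t\le\psi\le\varepsilon_0$, we have $1\le n\le t/2$, and so $\mathbb P(\Lambda\le n\mid\mathcal C)\le1/2$. Thus (4) is at least $n/2$. Integrate over $\eta'\in[\eta,\eta+\Delta]$ and let $h\to0$. ∎

**Corollary 5.** *Suppose $\kappa_t^0\to0$. For all $\eta'>\eta>0$ there is $c>0$ such that $k_t^{\eta'}\le e^{-c\sqrt t}k_t^\eta$ for all large $t$.*

*Proof.* Let $\varepsilon$ be small, and suppose that $\psi_t^\alpha\le\varepsilon$ for all $t\ge T$. Put $\alpha'=\alpha+\varepsilon^{1/4}$. By Proposition 4,
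$$\kappa_s^{\alpha'}\le\exp(-c\varepsilon^{-1/4})\le\varepsilon/2\qquad(s\ge T).$$
Hence $t\psi_t^{\alpha'}\le\max(T\varepsilon,t\varepsilon/2)$ for $t\ge T$. In particular $\psi_t^{\alpha'}\le\varepsilon/2$ for all $t\ge2T$.

Since $\psi_t^0\to0$, we may start at $\alpha=0$, with $\varepsilon$ so small that $\sum_{j\ge0}(2^{-j}\varepsilon)^{1/4}\le\eta$. Iterating gives $\psi_t^\eta\le2^{-j}\varepsilon$ for $t\ge2^jT$. Thus $\psi_t^\eta=O(1/t)$, and one more application of Proposition 4 finishes the proof. ∎

The next lemma turns pointwise decay into a bound on the operator norm.

**Lemma 6.** *Suppose a contact process satisfies $\kappa_s\le Ce^{-c\sqrt s}$ for all $s$. Then $\|k_t\|\le3\exp\lceil t^{1/4}\rceil$ for all large integers $t$.*

*Proof.* Put $\ell=\lceil t^{1/4}\rceil$. Let $k^*(x,y)$ be the probability that $(x,0)\to(y,t)$ by a path with at most $t^2$ jumps. This kernel is symmetric and invariant, and (2) gives $\|k_t-k^*\|\le1$ for large $t$.

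Fix $n$ and work in the discrete model. Let $\mathbf y=(y_0,\dots,y_n)$, with $y_0=y_n=o$. A *$\mathbf y$-path* starts at $(o,0)$ and consists of $n$ periods. In period $i$ it moves from $y_{i-1}$ to $y_i$ in time $t$ with at most $t^2$ jumps. It then stays at $y_i$ during an interval $I_i$ of length $\ell$. The event $H_{\mathbf y}$ that some $\mathbf y$-path is open has probability
$$\mathbb P(H_{\mathbf y})=e^{-n\ell}\prod_{i=1}^nk^*(y_{i-1},y_i).$$

Fix a $\mathbf y$-path $\pi$ and $1\le i<n$. Let $\mathcal B_i$ be the event that an open path using no bond of $\pi$ starts on $\pi$ before $I_i$ and ends on $\pi$ after $I_i$. Sum over its first bond, in period $i-p$, and its last bond, in period $i+1+q$. By (P2),
$$\mathbb P(\mathcal B_i)\le\big(\lambda d(t+\ell)+t^2\big)^2\sum_{p,q\ge0}Ce^{-c\sqrt{\ell+(p+q)t}}+o(1)\qquad(h\to0).$$
This is at most $1/2$ if $t$ is large, independently of $n$, and $h$ is then small.

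The events $\mathcal B_i$ are increasing and do not depend on the bonds of $\pi$. Condition on $\pi$ being the first open $\mathbf y$-path. By (P1) and Harris's inequality, no $\mathcal B_i$ occurs with probability at least $2^{-n}$.

An open $\mathbf y'$-path with $y_i'\ne y_i$ has the same endpoints as $\pi$ and is disjoint from $\pi$ during $I_i$. It therefore forces $\mathcal B_i$. So, given $H_{\mathbf y}$, with probability at least $2^{-n}$ no other $H_{\mathbf y'}$ occurs. Summing these disjoint events gives
$$1\ge2^{-n}\sum_{\mathbf y}\mathbb P(H_{\mathbf y})=(2e^\ell)^{-n}(k^*)^n(o,o).$$
Let $h\to0$. By the spectral theorem and transitivity,
$$\|k^*\|=\lim_{n\to\infty}\big((k^*)^{2n}(o,o)\big)^{1/2n}\le2e^\ell.\qquad∎$$

**Proof of Theorem 2.** We show that if $k_t(o,o)\to0$ at some $\lambda$, then $\|k_t\|$ decays exponentially at every smaller parameter.

By (1), $\kappa_t^0\to0$. Fix $\eta>0$. Corollary 5 gives, for large $t$,
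$$\kappa_t^{2\eta}\le e^{-c\sqrt t},\qquad k_t^{3\eta}\le e^{-c\sqrt t}k_t^{2\eta}.$$
After a time change, Lemma 6 applies to the process with superscript $2\eta$. So along a sequence $t\to\infty$,
$$\|k_t^{3\eta}\|\le3\exp(Ct^{1/4}-c\sqrt t)\to0 .$$
Submultiplicativity gives exponential decay at the parameter $\lambda e^{-3\eta}/(1+3\eta)$. As $\eta$ varies, this parameter covers $(0,\lambda)$.

We have $k_t(o,o)\to0$ at every parameter below $\lambda_2$, so the first assertion follows. If $k_t(o,o)\to0$ at some $\lambda>\lambda_2$, then (3) would exclude local survival on $(\lambda_2,\lambda)$, a contradiction. ∎

**Proof of Theorem 1 for amenable $G$.** Choose finite sets $F_n$ with $|\partial F_n|/|F_n|\to0$. Then $\langle\mathbf 1_{F_n},k_t\mathbf 1_{F_n}\rangle/|F_n|\to m_t$, so $\|k_t\|=m_t$. If $\lambda<\lambda_2$, Theorem 2 gives $m_t\to0$, and the process dies out. Hence $\lambda_1=\lambda_2$. ∎

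## 4. The nonamenable case

Let $G$ be nonamenable. Until the last step of this section, fix $\lambda=\lambda_1$.

### 4.1 Two estimates

**Lemma 7.** *We have $m_t\ge1$ for all $t$, and $M_t=e^{o(t)}$.*

*Proof.* If $m_t<1$ for some $t$, the same holds at a slightly larger parameter. The process would die out there by submultiplicativity, which is impossible.

Aizenman and Jung [AJ] proved that on a transitive graph, $\mathbb E|\xi_t^o|$ decays exponentially at every parameter below $\lambda_1$. Adding recovery marks at rate $\eta>0$ produces a time change of such a process. A given path of duration $t$ avoids the added marks with probability $e^{-\eta t}$. Hence $e^{-\eta t}m_t$ is bounded for every $\eta>0$. ∎

Let $R_t(x,y;x',y')$ be the covariance of the indicators of $\{(x,0)\to(y,t)\}$ and $\{(x',0)\to(y',t)\}$. It is nonnegative by Harris's inequality.

**Lemma 8.** *There is $C\ge1$ such that, with $\Theta_t=C(1+t)^4M_t^2$, every $f:V\to[0,1]$ satisfies*
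$$\sum_yf(y)\sum_{x',y'}R_t(x,y;x',y')\le\Theta_t\Big(\sum_yf(y)k_t(x,y)+e^{-t^2}\Big).$$

*Proof.* In the discrete model, let $\Pi$ be the first open path from $(x,0)$ to $(y,t)$. By (P1),
$$R_t(x,y;x',y')\le\sum_\pi\mathbb P(\Pi=\pi)\,\mathbb P\big((x',0)\to(y',t)\text{ in }\omega\cup\pi\text{ but not in }\omega\big).$$
A path realising the last event meets $\pi$. Its parts before the first meeting and after the last meeting are open in $\omega$, and they occupy disjoint time intervals. Either part may be empty. If $\pi$ has $j$ jumps, (P2) therefore bounds the sum of the last probability over $x',y'$ by
$$\big(1+(\lambda dt+j)M_t\big)^2\le M_t^2(1+\lambda dt+j)^2 .$$

Put $j_0=C_0(1+t)^2$, with $C_0$ large. Paths with $j\le j_0$ give the first term of the claimed bound. By (2), the other paths contribute at most
$$M_t^2\sum_{j>j_0}(1+\lambda dt+j)^2\frac{(\lambda dt)^j}{j!}\le M_t^2\sum_{j>j_0}9j^2e^{-2j}\le CM_t^2e^{-t^2}.$$
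Let $h\to0$ and apply Fatou's lemma. ∎

Define the symmetric kernel $Q_t(x,x')=\mathbb E|\xi_t^x\cap\xi_t^{x'}|$. Its entries are at most $m_t$. Taking $f\equiv1$ bounds both $\mathbb E|\xi_t^o|^2$ and the row sums of $Q_t$ by $m_t^2+\Theta_t(m_t+1)$. Thus
$$\mathbb E|\xi_t^o|^2\le3\Theta_tM_t,\qquad\|Q_t\|\le3\Theta_tM_t. \tag{7}$$

### 4.2 Subkernels whose norm is much smaller than their mass

Call $\theta>0$ *attainable* if there are a sequence of integers $L\to\infty$ and invariant kernels $0\le S\le k_L$ such that, with $D=1/\|S\|_1$,
$$\log D\asymp L,\qquad\|S\|\le D^{-1-\theta+o(1)} .$$
Along such a sequence, Lemma 7 gives
$$L,\ M_L,\ \Theta_L=D^{o(1)},\qquad e^{-L^2}\le1/D\ \text{ eventually}. \tag{8}$$

**Proposition 9.** *Every $\theta>0$ is attainable.*

*Proof.* An *endpoint rule* consists of a bounded stopping time $\tau$, with positive integer values, and a decision made at time $\tau$. The decision is either to fail or to select a vertex $Y\in\xi_\tau^o$. A rule may use the graphical representation and independent randomness. We require the law of $(\tau,Y)$ to be invariant under the stabiliser of $o$. Then $B(o,y)=\mathbb P(Y=y)$ extends to an invariant kernel $B$.

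Call the rule *$\theta$-good* if $0<\|B\|_1<1$ and $\|B\|\le\|B\|_1^{1+\theta}$.

*Step 1: a $\theta$-good rule makes $\theta$ attainable.* Suppose $\tau\le T$. Apply the rule $J$ times in succession, restarting from the selected space-time point each time. By the strong Markov property, the resulting rule has kernel $B^J$, and its duration lies in $[J,JT]$.

Some duration $L$ carries success probability at least $\|B\|_1^J/(JT)$. Let $S$ be the part of $B^J$ with this duration. Then $S\le k_L$, $\|S\|\le\|B\|^J$, and $\|S\|_1=\|B\|_1^{J+o(J)}$. Let $J\to\infty$.

*Step 2: some rule is $\theta$-good for some $\theta>0$.* Put $c=\min_{y\sim o}k_1(o,y)\in(0,1)$. At time $1$ choose a uniform neighbour $y$ of $o$. If $y$ is infected, select it with probability $c/k_1(o,y)$. Otherwise fail. Then $B=cP$, where $P$ is the simple random walk kernel. Nonamenability gives $\|P\|<1$, by Cheeger's inequality.

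*Step 3: if $\theta$ is attainable, some rule is $1.1\theta$-good.* The idea is to let the critical process run freely while all its particles attempt an $S$-step.

Take $L,S,D$ as in the definition. Let $n$ be the least integer such that
$$\chi:=\sum_{j=0}^{n-1}m_{jL}\ge D^{1/10}.$$
By Lemma 7 and submultiplicativity,
$$n\le\chi\le(1+m_L)D^{1/10},\qquad M_{nL}\le\chi M_L .$$
Hence $\chi=D^{1/10+o(1)}$, and (7) gives
$$\sum_{j<n}\mathbb E|\xi^o_{jL}|^2\le3n\,\Theta_{nL}M_{nL}\le D^{8/10+o(1)}. \tag{9}$$

Put $f(z,z')=S(z,z')/k_L(z,z')$. Mark each triple $(j,z,z')$ independently with probability $f(z,z')$. Let $X_j$ count the marked triples $(j,z,z')$ with
$$z\in\xi^o_{jL}\quad\text{and}\quad(z,jL)\to(z',(j+1)L).$$
Put $X=\sum_{j<n}X_j$. Then $\mathbb EX=\chi/D$.

Let $\mathcal F_j$ contain the graphical representation up to time $jL$ and the marks with index less than $j$. Write $N_j=|\xi^o_{jL}|$. Lemma 8 and (8) give
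$$\mathbb E[X_j^2\mid\mathcal F_j]\le\frac{N_j^2}{D^2}+\frac{3\Theta_LN_j}{D}.$$
Next, $N_{j+1}$ is at most the number of pairs $(z,z')$ with $z\in\xi^o_{jL}$ and $(z,jL)\to(z',(j+1)L)$. So the same lemma gives
$$\mathbb E[X_jN_{j+1}\mid\mathcal F_j]\le\frac{N_j^2m_L+2\Theta_LN_j}{D}\le\frac{3\Theta_LN_j^2}{D}.$$
Finally, $\mathbb E[\sum_{i>j}X_i\mid\mathcal F_{j+1}]\le N_{j+1}\chi/D$. Combining these bounds with (9),
$$\mathbb EX^2\le\frac{3\Theta_L\chi}{D}+\frac{1+6\Theta_L\chi}{D^2}\sum_{j<n}\mathbb EN_j^2\le D^{-9/10+o(1)} .$$
Since $(\mathbb EX)^2/\mathbb EX^2\le\mathbb P(X>0)\le\mathbb EX$, we get $\mathbb P(X>0)=D^{-9/10+o(1)}$.

Define a new rule as follows. Stop at time $(j+1)L$ for the first $j$ with $X_j>0$. Choose one of the triples counted by $X_j$ uniformly and select its endpoint $z'$. If $X=0$, fail at time $nL$. The kernel of this rule satisfies $B\le\sum_{j<n}k_{jL}S$. Therefore
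$$\|B\|_1=D^{-9/10+o(1)},\qquad\|B\|\le\chi\|S\|\le D^{-9/10-\theta+o(1)} .$$
Since $10/9>1.1$, the rule is $1.1\theta$-good for large $L$.

Starting from Step 2 and alternating Steps 1 and 3 proves the proposition. ∎

### 4.3 A second-moment bound

Fix $L$ and $s\ge0$. For a nonnegative $\phi\in\ell^2(V)$ and an invariant $f:V^2\to[0,1]$, define
$$Z_y^{\phi,f}=\sum_{z,z'}\phi(z)f(z,z')\,\mathbf 1\{(z,0)\to(z',L)\to(y,L+s)\}.$$
Write $S_f(z,z')=f(z,z')k_L(z,z')$.

**Lemma 10.** *If $\|S_f\|_1\ge e^{-L^2}$, then*
$$\mathbb E\sum_y(Z_y^{\phi,f})^2\le\big(3\Theta_sM_s\|S_f\|^2+2\Theta_Lm_s\|S_f\|_1\big)\|\phi\|^2 .$$

*Proof.* By independence before and after time $L$, the left side equals
$$\sum_{z,z',v,v'}\phi(z)\phi(v)f(z,z')f(v,v')\big[k_L(z,z')k_L(v,v')+R_L(z,z';v,v')\big]Q_s(z',v').$$
The product term is $\langle S_f^{\mathsf T}\phi,Q_sS_f^{\mathsf T}\phi\rangle$, which we bound by (7). For the covariance term, use $Q_s\le m_s$, the inequality $2\phi(z)\phi(v)\le\phi(z)^2+\phi(v)^2$, and symmetry. This bounds it by
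$$m_s\sum_z\phi(z)^2\sum_{z'}f(z,z')\sum_{v,v'}R_L(z,z';v,v').$$
Now apply Lemma 8. ∎

### 4.4 Proof of Theorem 1 for nonamenable $G$

By Proposition 9, choose $L,S,D$, with $L$ sufficiently large, so that (8) applies and $\|S\|\le D^{-100}$. Put $f=S/k_L$ entrywise.

Whenever $s\le D^{11}$ and $M_s\le D^2$, we have $\Theta_sM_s=O(D^{50})$. Lemma 10, applied to $f$ and to the constant function $1$, then gives
$$\mathbb E\sum_y(Z_y^{\phi,f})^2\le3\Theta_LD\,\|\phi\|^2,\qquad\mathbb E\sum_y(Z_y^{\phi,1})^2\le D^{51}\|\phi\|^2. \tag{10}$$

*Step 1: $m_s<D^2$ for all $s\le D^{11}$.* Otherwise, let $s\le D^{11}$ be the first time at which $m_s=D^2$. For a finite nonempty set $A$, put $Z_y=Z_y^{\mathbf 1_A,f}$. Then $\mathbb E\sum_yZ_y=|A|m_s/D=|A|D$, and $Z_y>0$ implies $y\in\xi^A_{L+s}$. Cauchy–Schwarz and (10) give
$$\mathbb E|\xi_{L+s}^A|\ge\frac{(|A|D)^2}{3\Theta_LD|A|}\ge2|A| .$$
This holds for every finite $A$, so $m_{i(L+s)}\ge2^i$ for all $i$. That contradicts Lemma 7.

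*Step 2: a time average of $k_t$ is a strict contraction.* Put
$$n=\lfloor D^{10}\rfloor,\qquad t=nL\le D^{11},\qquad\bar k=\frac1n\sum_{j=0}^{n-1}k_{jL}.$$
We show that $\|\bar k\|\le1/2$. Let $\phi\ge0$ be finitely supported, with $\|\phi\|=1$. For $0\le j<n$, set
$$W_j(x,y)=\sum_{z,z'}\phi(z)f(z,z')\,\mathbf 1\{(x,0)\to(z,jL)\to(z',(j+1)L)\to(y,t)\},$$
and let $W=\sum_jW_j$. Since $m_s\ge1$ for all $s$,
$$\mathbb E\sum_{x,y}\phi(x)W(x,y)=\frac1D\sum_j\langle\phi,k_{jL}\phi\rangle\,m_{t-(j+1)L}\ge\frac nD\langle\phi,\bar k\phi\rangle. \tag{11}$$

We first bound the diagonal terms of the second moment. For any $z,v$, the expected number of $x$ such that $(x,0)$ is connected to both $(z,jL)$ and $(v,jL)$ is at most $m_{jL}\le D^2$. This number is independent of everything after time $jL$. Hence (10) gives
$$\mathbb E\sum_{x,y}W_j(x,y)^2\le D^2\cdot3\Theta_LD\le D^4 .$$

Now let $i<j$. Write $\tilde Z_y^{\phi}$ for $Z_y^{\phi,1}$, shifted to start at time $jL$ and end at time $t$. Then
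$$W_j(x,y)\le\tilde Z_y^\phi,\qquad\sum_xW_i(x,y)\le\tilde Z_y^{\Phi},$$
where
$$\Phi(v)=\sum_{x,z,z'}\phi(z)f(z,z')\,\mathbf 1\{(x,0)\to(z,iL)\to(z',(i+1)L)\to(v,jL)\}.$$
The random function $\Phi$ is independent of everything after time $jL$. Its mean is
$$g=m_{iL}\,k_{(j-i-1)L}\,S^{\mathsf T}\phi,\qquad\text{so}\qquad\|g\|\le D^4\|S\|\le D^{-96}.$$
Since $\tilde Z_y^\Phi$ is linear in $\Phi$, Cauchy–Schwarz and (10) give
$$\mathbb E\sum_{x,y}W_i(x,y)W_j(x,y)\le\mathbb E\sum_y\tilde Z_y^{g}\tilde Z_y^\phi\le D^{51}\|g\|\le D^{-45}.$$
Altogether,
$$\mathbb E\sum_{x,y}W(x,y)^2\le nD^4+n^2D^{-45}\le2nD^4 .$$

The variable $W(x,y)$ vanishes unless $(x,0)\to(y,t)$. So (11) and Cauchy–Schwarz give
$$\frac{n^2}{D^2}\langle\phi,\bar k\phi\rangle^2\le\Big(\sum_{x,y}\phi(x)^2k_t(x,y)\Big)\cdot2nD^4\le2nD^6 .$$
Thus $\langle\phi,\bar k\phi\rangle^2\le2D^8/n\le1/4$. The kernel $\bar k$ is symmetric with nonnegative entries, so $\|\bar k\|\le1/2$.

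*Step 3: conclusion.* Keep $n$ and $L$ fixed. By continuity, $\|\bar k\|<1$ at some $\lambda>\lambda_1$. Work at this $\lambda$.

Let $(\sigma_i)$ be a random walk from $0$ with steps uniform on $\{0,\dots,n-1\}$. By (1),
$$\mathbb E\,k_{\sigma_iL}(o,o)\le\bar k^{\,i}(o,o)\le\|\bar k\|^i .$$
The walk visits each integer $j\ge1$ with probability at least $1/n$, because it must visit $[j-n+1,j-1]$. Summing over $i$ therefore gives $\sum_jk_{jL}(o,o)<\infty$.

For $s\in[jL,(j+1)L]$ we have $k_s(o,o)\le e^Lk_{(j+1)L}(o,o)$. So (3) applies, and $\lambda_2\ge\lambda>\lambda_1$. ∎

## 5. The Williams–Bjerknes model

The dual process $\hat\zeta_t$ is the branching coalescing random walk. It is additive, never dies out, and has generator
$$\mathcal L_\beta F(A)=\sum_{x\in A}\sum_{y\sim x}\Big(F\big((A\setminus\{x\})\cup\{y\}\big)-F(A)+(\beta-1)\big[F(A\cup\{y\})-F(A)\big]\Big).$$
We use two standard relations; see [LTV, §2].

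* *Duality:* $\mathbb P(\zeta_t^A\cap B\ne\emptyset)=\mathbb P(A\cap\hat\zeta_t^B\ne\emptyset)$.
* *Thinning* [SL]: let $\operatorname{Thin}(A)$ keep each point of $A$ independently with probability $p=1-1/\beta$. Then $\operatorname{Thin}(\zeta_t^A)$ has the law of $\hat\zeta_t$ started from $\operatorname{Thin}(A)$.

The main step below shows that conditioning the dual to hit $o$ quickly helps it less than a small increase of $\beta$ does. Comparisons of this kind were introduced for percolation by Vanneuville [V].

**Proof of Theorem 3.** Let $\tau$ be the first time the dual contains $o$. For $x\sim y$, let $\sigma_{xy}$ be the first time $\hat\zeta^x$ contains $\{x,y\}$.

*Step 1: the dual is recurrent at $\beta_0$.* Let $q>0$ be the probability of local survival from one vertex. On that event every vertex is infected at some time, almost surely. So $\zeta^x$ hits $o$ with probability at least $q$, for every $x$.

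Put $u(A)=\mathbb P_A(\tau<\infty)$ and $U(A)=\mathbb E\,u(\operatorname{Thin}A)$. Since $u$ is excessive for the dual, the thinning relation makes $U(\zeta_t^x)$ a supermartingale. Also $U(A)\ge p$ whenever $o\in A$. Optional stopping gives $pu(\{x\})\ge pq$.

Thus $u\ge q$ on all nonempty sets. The dual never dies, so by Lévy's zero–one law it visits every vertex at arbitrarily late times. Hence $\sigma_{xy}<\infty$ almost surely.

*Step 2: exponential moments at $\beta$.* Put $\varepsilon=(\beta-\beta_0)/(8\beta)$. Choose $s>0$ so small that $\mathbb E^{\beta_0}e^{-s\sigma_{xy}}\ge1/(1+\varepsilon)$ for all $x\sim y$. For finite nonempty $A$, define $F(A)=\mathbb E_A^{\beta_0}e^{-s\tau}$.

By additivity, $F(A)=\mathbb E^{\beta_0}\max_{x\in A}e^{-s\tau_x}$, where $\tau_x$ is the hitting time for $\hat\zeta^x$. So $F$ is increasing and submodular. The strong Markov property at $\sigma_{xy}$ gives $F(\{x,y\})\le(1+\varepsilon)F(\{x\})$. Consequently, for $x\in A$ and $y\sim x$,
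$$0\le a_{xy}:=F(A\cup\{y\})-F(A)\le\varepsilon F(\{x\})\le\varepsilon F(A),$$
$$0\le b_{xy}:=F(A\cup\{y\})-F\big((A\setminus\{x\})\cup\{y\}\big)\le\varepsilon F(\{y\})\le2\varepsilon F(A).$$

Let $a$ and $b$ be the sums of these quantities over $x\in A$ and $y\sim x$. If $o\notin A$, then
$$\beta_0a-b=\mathcal L_{\beta_0}F(A)=sF(A).$$
In particular $b\le\beta_0a$, and $\mathcal L_\beta F(A)=sF(A)+(\beta-\beta_0)a$.

Every jump $\Delta$ of $F$ satisfies $|\Delta|\le2\varepsilon F$, so
$$\frac1{F+\Delta}-\frac1F\le\frac{-\Delta+4\varepsilon|\Delta|}{F^2}.$$
At rate $\beta$, the rate-weighted sum of $|\Delta|$ is at most $\beta a+b\le2\beta a$. Therefore, on sets not containing $o$,
$$F^2\,\mathcal L_\beta(1/F)\le-sF-(\beta-\beta_0)a+8\varepsilon\beta a=-sF .$$
Thus $e^{s(t\wedge\tau)}/F(\hat\zeta_{t\wedge\tau})$ is a nonnegative supermartingale at rate $\beta$. Since $F\le1$,
$$\mathbb E_{\{x\}}^\beta e^{s\tau}\le1/F(\{x\})\le(1+\varepsilon)^{\operatorname{dist}(x,o)}. \tag{12}$$
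On trees, this improves the superpolynomial tail bound of [LTV] to an exponential one.

*Step 3: fixation.* Work at rate $\beta$. At its first transition, a particle at $x$ branches to $y$ with a fixed positive probability. Otherwise there is a particle at or next to $x$, and by (12) the dual occupies $x$ again within bounded expected time. Repeating this trial shows that $\mathbb E\sigma_{xy}<\infty$.

For any initial set $A$, put $g_t(B)=\mathbb P(A\cap\hat\zeta_t^B\ne\emptyset)$. The strong Markov property gives
$$g_t(\{x\})\ge\mathbb E\big[g_{t-\sigma_{xy}}(\{x,y\});\ \sigma_{xy}\le t\big].$$
By duality, for every $T$,
$$\int_0^T\mathbb P(x\notin\zeta_t^A,\ y\in\zeta_t^A)\,dt=\int_0^T\big(g_t(\{x,y\})-g_t(\{x\})\big)\,dt\le\mathbb E\sigma_{xy}.$$
So neighbours disagree for a finite expected time, and each vertex flips finitely often. Hence $\zeta_t^A$ converges pointwise to $\emptyset$ or to $V$.

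From every nonempty state, $o$ is later infected with probability at least $q$. By Lévy's zero–one law, on the event of survival $o$ is infected at arbitrarily late times. The limit on that event is therefore $V$. ∎

## References

[AJ] M. Aizenman and P. Jung, On the critical behavior at the lower phase transition of the contact process, *ALEA* 3 (2007), 301–320.

[BG1] C. Bezuidenhout and G. Grimmett, The critical contact process dies out, *Ann. Probab.* 18 (1990), 1462–1482.

[BG2] C. Bezuidenhout and G. Grimmett, Exponential decay for subcritical contact and percolation processes, *Ann. Probab.* 19 (1991), 984–1009.

[H] T. Hutchcroft, Percolation on hyperbolic graphs, *Geom. Funct. Anal.* 29 (2019), 766–810.

[Hu] X. Huang, Exponential growth and continuous phase transitions for the contact process on trees, *Electron. J. Probab.* 25 (2020), no. 77.

[La] S. Lalley, Growth profile and invariant measures for the weakly supercritical contact process on a homogeneous tree, *Ann. Probab.* 27 (1999), 206–225.

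[Li] T. Liggett, Multiple transition points for the contact process on the binary tree, *Ann. Probab.* 24 (1996), 1675–1710.

[LTV] O. Louidor, R. Tessler and A. Vandenberg-Rodes, The Williams Bjerknes model on regular trees, arXiv:1211.5694.

[Ly] R. Lyons, Phase transitions on nonamenable graphs, *J. Math. Phys.* 41 (2000), 1099–1126.

[M] M. Menshikov, Coincidence of critical points in percolation problems, *Soviet Math. Dokl.* 33 (1986), 856–859.

[O] OpenAI, Nonuniqueness of percolation on nonamenable quasi-transitive graphs, preprint, September 2026, github.com/openai/math.

[P] R. Pemantle, The contact process on trees, *Ann. Probab.* 20 (1992), 2089–2116.

[PS] R. Pemantle and A. Stacey, The branching random walk and contact process on Galton–Watson and nonhomogeneous trees, *Ann. Probab.* 29 (2001), 1563–1590.

[Sc] R. Schonmann, Multiplicity of phase transitions and mean-field criticality on highly non-amenable graphs, *Comm. Math. Phys.* 219 (2001), 271–322.

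[SL] A. Sudbury and P. Lloyd, Quantum operators in classical probability theory IV, *Ann. Probab.* 25 (1997), 96–114.

[St] A. Stacey, The existence of an intermediate phase for the contact process on trees, *Ann. Probab.* 24 (1996), 1711–1726.

[Sw] J. Swart, The contact process seen from a typical infected site, arXiv:math/0507578.

[V] H. Vanneuville, Sharpness of Bernoulli percolation via couplings, arXiv:2201.08223.
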